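\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\hfill$\Box$\medskip}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Rigidity of crossed products and limit C*-algebras\\ with Kazhdan coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
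\maketitle

\begin{abstract}
Let $A$ be a C*-algebra that has a unique tracial state and is generated by a
group with property (T), and let a countable amenable group $G$ act on it
strongly outerly. We prove that, among algebras of the same form,
$(C\otimes A)\rtimes G$ determines the C*-dynamical system $(C,G)$ up to stable
outer conjugacy and induction from a subgroup of finite index. Here $C$ is any
separable unital nuclear C*-algebra whose nonzero quotients have traces, and the
stabilizers in its spectrum are torsion free. In particular, for one fixed
automorphism of one simple separable exact algebra $A$, the crossed product
$C(X,A)\rtimes\Z$ is a complete invariant for flip conjugacy of totally minimal
homeomorphisms. As an application we construct continuum many pairwise
non-isomorphic generalized Bunce-Deddens algebras which are simple, exact,
monotracial and $\cZ$-stable, and which have the same Elliott invariant, the same
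KK-class and the same II$_1$ factor.

\textbf{2020 Subject Classification} Primary: 46L55.
Secondary: 46L05, 46L35, 22D55, 37B05.

\textbf{Key words:} Crossed products, Bunce-Deddens algebras, property (T),
rigidity, flip conjugacy.
\end{abstract}

\section{Introduction}

Our aim is to find out how much of an automorphism can be read from the
C*-algebra that it generates. We show that, for a large class of crossed
products and generalized Bunce-Deddens algebras, the underlying topological
dynamical system can be recovered.

Bunce and Deddens \cite{BD} built simple C*-algebras from periodic weighted
shifts and classified them by supernatural numbers. Solel \cite{So} let the
weights lie in a unital C*-algebra $A$ carrying an automorphism $\alpha$. His
algebra $\cB_\alpha(\{n_k\})$ is a direct limit of the algebras
$M_{n_k}(A\rtimes_{\alpha^{n_k}}\Z)$. It is also the crossed product of
$C(\Omega)\otimes A$ by the product of $\alpha$ with the odometer on a Cantor set
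$\Omega$. He solved the isomorphism problem for irrational rotations by means of
$K_0$, and showed that in general even the supernatural number may be lost.

The nuclear case is now well understood, and there the algebra usually forgets
most of the dynamics. The crossed product of a Cantor minimal system retains only
its strong orbit equivalence class \cite{GPS}. A minimal homeomorphism of an
infinite compact metrizable space has a $\cZ$-stable crossed product exactly when
its mean dimension is zero \cite{EN,OA}, where $\cZ$ is the Jiang-Su algebra, and
the crossed product is then determined by K-theory and traces \cite{CGSTW}.
Moreover, two simple separable unital nuclear $\cZ$-stable algebras are
isomorphic as soon as some unital embedding of one in the other is invertible on
KK-theory and traces \cite{Sc}. To recover a homeomorphism one usually keeps
additional structure, such as a nonselfadjoint subalgebra \cite{DK}. For simple
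non-nuclear algebras with a unique trace, the standard route to rigidity is to
pass to the associated II$_1$ factor, as in \cite{Ph,CI}. That route cannot
distinguish systems which are conjugate in the measurable sense.

Here we use property (T) to recover topological information. Let $A$ have a
unique tracial state and be generated by a Kazhdan group, and let an amenable
group $G$ act on $A$ strongly outerly. Given an action of $G$ on a nuclear
algebra $C$, we study $(C\otimes A)\rtimes G$. The precise hypotheses, and the
bimodules on which the arguments are carried out, are described in
Section~\ref{prel}.

Section~\ref{structure} contains the main result, Theorem~\ref{main}: if two such
crossed products are stably isomorphic, then the two actions on the nuclear
algebras are induced from stably outer conjugate actions of subgroups of finite
index. For commutative $C$ this gives topological conjugacy
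(Corollary~\ref{spaces}). For the trivial group it says that $A$ can be cancelled
from $C\otimes A$ (Corollary~\ref{cancel}). For Solel's algebras it shows that
$\cB_{\gamma\otimes\alpha}(\{n_k\})$ remembers the algebra on which $\gamma$ acts
(Corollary~\ref{bd}).

In Section~\ref{example} we take $A=C^*_r(EL_3(\Z[t]))$, with the automorphism
induced by $t\mapsto t+1$. The crossed product is then a complete invariant for
flip conjugacy of totally minimal homeomorphisms (Theorem~\ref{complete}). We
then return to the irrational rotation and blow up one of its orbits. This
produces continuum many simple exact $\cZ$-stable generalized Bunce-Deddens
algebras, no two of them stably isomorphic, all containing one fixed algebra by an
inclusion that is a KK-equivalence and is weakly dense in the tracial
representation (Theorem~\ref{family}). Thus the theorem of \cite{Sc} fails for
exact algebras, even if the II$_1$ factor is added to the invariant.

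Several of our tools are classical. Passing from a hypertrace to a finite
bimodule by property (T) comes from the work of Connes and Jones \cite{CJ},
Kirchberg \cite{Ki} and Popa \cite{Po}. Kazhdan projections go back to \cite{AW},
and their use for bimodules over a C*-algebra is close to \cite{Br}. The new
point is that the first tool applies at \emph{every} point of the spectrum of
$C$, rather than at almost every point, and that the second then exhibits both
nuclear algebras as corners of a single C*-algebra. We stress that
Theorem~\ref{main} compares two decompositions of the same kind, and says nothing
about arbitrary crossed product decompositions. We do not know whether it holds
when $A$ is the reduced algebra of a free group.

\section{Preliminaries}\label{prel}

We write $\K$ for the compact operators on $\ell^2$ and $\hat C$ for the spectrum
of a C*-algebra $C$. An automorphism is \emph{inner} if it is implemented by a
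unitary multiplier. An action $\gamma$ of a group $G$ on $C$ induces the action
$g\pi=\pi\circ\gamma_g^{-1}$ on $\hat C$.

\begin{definition}\label{kazhdan}
A \emph{Kazhdan algebra} is a unital C*-algebra $A$ that has a unique tracial
state $\tau$ and is generated by a countable group $\Gamma$ of unitaries having
property (T). Its \emph{factor} is $M=\pi_\tau(A)''$. An action $\alpha$ of a
group $G$ on $A$ is \emph{strongly outer} if the extension of $\alpha_g$ to $M$
is outer for every $g\neq 1$.
\end{definition}

\begin{definition}\label{system}
A \emph{Kazhdan system} $(G,C,\gamma,A,\alpha)$ consists of a countable amenable
group $G$ and actions $\gamma$ and $\alpha$ of $G$ on nonzero C*-algebras $C$ and
$A$, such that
\begin{itemize}
\item[(i)] $A$ is a Kazhdan algebra and $\alpha$ is strongly outer;
\item[(ii)] $C$ is separable, unital and nuclear, and each of its nonzero
quotients has a tracial state;
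\item[(iii)] the stabilizer of each point of $\hat C$ is torsion free.
\end{itemize}
The \emph{algebra of the system} is
$\cC=(C\otimes A)\rtimes_{\gamma\otimes\alpha}G$. Its canonical unitaries are
denoted $u_g$.
\end{definition}

Condition (ii) holds for $C(X)$ and $C(X)\otimes\cZ$, with $X$ compact and
metrizable, and for all simple separable unital nuclear algebras with a trace.
Condition (iii) holds when $G$ is torsion free, and also when it acts freely on
$\hat C$.

Let $M$ and $N$ be finite factors with separable preduals. An $M$--$N$
\emph{bimodule} is a separable Hilbert space with commuting normal unital
actions of $M$ on the left and $N$ on the right. We write $\bar K$ for the
conjugate of $K$ and $\boxtimes$ for the relative tensor product. The
\emph{index} of a nonzero bimodule is the product of its left and right
dimensions. We shall use the following standard facts (see \cite{Bi}).
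\begin{itemize}
\item The index is at least $1$ and is multiplicative under $\boxtimes$.
\item A bimodule $K$ of finite index is a finite sum of irreducible ones, and
$K\boxtimes\bar K$ contains $L^2M$.
\item If the index is $1$, the two actions generate each other's commutants,
$K\boxtimes\bar K\cong L^2M$ and $\bar K\boxtimes K\cong L^2N$. We then call $K$
an \emph{equivalence}.
\end{itemize}
Bimodules with a unital C*-algebra on the left are defined in the same way,
except that the left action is just a unital representation. The commutants of the
left and right actions on a $\cC$--$N$ bimodule $\cH$ are denoted
$\End_\cC(\cH)$ and $\End_N(\cH)$. The latter is a semifinite factor, and its
finite projections are those whose ranges have finite dimension over $N$.

Property (T) will be used in two ways. First, $C^*(\Gamma)$ contains the
\emph{Kazhdan projection}, which acts in every unitary representation of $\Gamma$
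as the projection onto the invariant vectors \cite{AW}. Second, we need the
following well known lemma.

\begin{lemma}\label{T}
Let $Q$ be a semifinite factor and let $\Gamma$ be a group of unitaries in $Q$
with property (T). If some state on $Q$ is invariant under conjugation by
$\Gamma$, then $\Gamma$ commutes with a nonzero finite projection of $Q$.
\end{lemma}
\begin{proof}
Approximate the state by normal states and take convex combinations. This gives a
net of positive elements $x_i\in L^1(Q)$ of norm one with
$\|sx_is^*-x_i\|_1\to0$ for $s\in\Gamma$. By the Powers-St{\o}rmer inequality the
unit vectors $x_i^{1/2}\in L^2(Q)$ are almost invariant under conjugation. Hence
$L^2(Q)$ contains an invariant vector $\zeta\neq0$. For small $\varepsilon>0$ the
spectral projection $1_{(\varepsilon,\infty)}(|\zeta|)$ is as required.
\end{proof}

Fix a Kazhdan system with algebra $\cC$ and factor $M$. We let $A$ act on
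$M$-modules through $\pi_\tau$. For an $M$--$N$ bimodule $K$, let $gK$ be $K$
with its left action composed with $\alpha_g^{-1}$. Strong outerness says that the
bimodules $gL^2M$ are pairwise non-isomorphic. Since $gK\cong gL^2M\boxtimes K$,
the same is true of the bimodules $gK$ whenever $K$ is an equivalence.

Let $\pi\in\hat C$ act on $H_\pi$. Then $H_\pi\otimes K$ is a $(C\otimes A)$--$N$
bimodule. Its regular induced representation
$$\Ind(\pi,K)=\ell^2(G)\otimes H_\pi\otimes K$$
is a $\cC$--$N$ bimodule. Over $C\otimes A$ we have
\begin{equation}\label{res}
\Ind(\pi,K)=\bigoplus_{g\in G}H_{g\pi}\otimes gK ,
\end{equation}
and the unitaries $u_g$ translate the summands. The construction is additive in
$K$, and
\begin{equation}\label{rules}
\Ind(g\pi,gK)\cong\Ind(\pi,K),\qquad
\Ind(\pi,K)\boxtimes L\cong\Ind(\pi,K\boxtimes L).
\end{equation}

\begin{lemma}\label{irr}
Let $\pi,\pi'\in\hat C$ and let $K,K'$ be $M$--$N$ equivalences. Then
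$\Ind(\pi,K)$ is an irreducible $\cC$--$N$ bimodule. It is isomorphic to
$\Ind(\pi',K')$ if and only if $\pi'=g\pi$ and $K'\cong gK$ for some $g\in G$.
\end{lemma}
\begin{proof}
The summands in (\ref{res}) are irreducible and pairwise non-isomorphic. So an
endomorphism of $\Ind(\pi,K)$ is a scalar on each of them, and these scalars agree
because it commutes with every $u_g$. If $\Ind(\pi',K')\cong\Ind(\pi,K)$, then
$H_{\pi'}\otimes K'$ is isomorphic to some $H_{g\pi}\otimes gK$. Comparing the
actions of $C$ gives $\pi'=g\pi$, and comparing those of $A$ and $N$ gives
$K'\cong gK$. The converse is (\ref{rules}).
\end{proof}

The next property refers only to the algebra $\cC$, and not to its presentation
as a crossed product.

\begin{definition}\label{balanced}
A $\cC$--$N$ bimodule $\cH$ is \emph{balanced} if
\begin{itemize}
\item[(a)] some state on $\End_N(\cH)$ has the image of $\cC$ in its centralizer,
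and
\item[(b)] some state on $\End_\cC(\cH)$ has the image of $N$ in its centralizer.
\end{itemize}
\end{definition}

\begin{lemma}\label{bal}
For every $\pi\in\hat C$, the $\cC$--$M$ bimodule $\cH=\Ind(\pi,L^2M)$ is
balanced. If $p\in M_n(\cC)$ is a full projection, then the
$pM_n(\cC)p$--$M$ bimodule $p\cH^n$ is balanced too.
\end{lemma}
\begin{proof}
The algebra $\pi(C)$ is nuclear and has a tracial state. Traces on nuclear
algebras are amenable \cite[Chapter 6]{BO}, so there is a state $\phi$ on
$B(H_\pi)$ with $\pi(C)$ in its centralizer. The state
$\psi=\phi\circ(\id\otimes\tau)$ on $B(H_\pi)\bar\otimes M$ then has
$\pi(C)\otimes M$ in its centralizer. An element $T$ of
$\End_M(\cH)=B(\ell^2G)\bar\otimes B(H_\pi)\bar\otimes M$ is a matrix
$(T_{g,h})$ over $B(H_\pi)\bar\otimes M$. Using a left invariant mean $m$ on $G$,
set
$$\Psi(T)=m\big(g\mapsto\psi(T_{g,g})\big).$$
Elements of $C\otimes A$ act by diagonal matrices with entries in
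$\pi(C)\otimes M$, and conjugation by $u_g$ translates the diagonal. Hence all
these operators lie in the centralizer of $\Psi$. This proves (a).

For (b), take a unit vector $\zeta\in H_\pi$ and let
$\xi=\delta_1\otimes\zeta\otimes\hat1$. For a unitary $s\in A$ we have
$\xi s=s\xi$. So, for $T\in\End_\cC(\cH)$,
$$\langle T(\xi s),\xi s\rangle=\langle Ts\xi,s\xi\rangle
=\langle T\xi,\xi\rangle .$$
The vector state of $\xi$ is normal and $\pi_\tau(A)$ is weakly dense in $M$, so
(b) follows.

Now consider $p$. The functional $\mathrm{Tr}_n\otimes\Psi$ has $M_n(\cC)$ in its
centralizer, and it does not vanish at $p$ because $p$ is full. Its normalized
restriction to $pM_n(\End_M(\cH))p$ gives (a) for $p\cH^n$. Fullness also implies
that $T\mapsto(1_n\otimes T)p$ is an isomorphism of $\End_\cC(\cH)$ onto the
commutant of $pM_n(\cC)p$. It respects the right action, which gives (b).
\end{proof}

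\section{The structure of $(C\otimes A)\rtimes G$}\label{structure}

We first show that irreducible balanced bimodules are induced.

\begin{proposition}\label{induced}
Let $(G,C,\gamma,A,\alpha)$ be a Kazhdan system with algebra $\cC$ and factor
$M$, and let $N$ be the factor of some Kazhdan algebra. Every irreducible
balanced $\cC$--$N$ bimodule $\cH$ is isomorphic to $\Ind(\pi,K)$, for some
$\pi\in\hat C$ and some irreducible $M$--$N$ bimodule $K$ of finite index.
\end{proposition}
\begin{proof}
Let $\Gamma$ and $\Lambda$ be groups of unitaries with property (T) that generate
$A$ and $N$, respectively.

\emph{Step 1: finite right dimension.} By (a) and Lemma~\ref{T}, $A$ commutes
with a nonzero finite projection $r$ of $Q=\End_N(\cH)$. For any such $r$, the
unital homomorphism $A\to rQr$ preserves the normalized traces, since $A$ has only
one tracial state. It therefore extends to a normal embedding of $M$. So $r\cH$ is an
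$M$--$N$ bimodule of finite right dimension.

The family of all such projections $r$ is invariant under conjugation by the
unitaries of $C$ and by the $u_g$. As $\cH$ is irreducible, their ranges span
$\cH$. In particular the action of $A$ on all of $\cH$ extends to a normal action
of $M$.

\emph{Step 2: finite left dimension.} Let $Q_1$ be the commutant of $M$ on $\cH$.
It is a semifinite factor containing the images of $C$ and $N$. Since $C$ is
separable and nuclear, the von Neumann algebra that it generates on $\cH$ is
injective with separable predual. Hence it is generated by an increasing sequence
of finite dimensional unital subalgebras \cite[Chapter XVI]{Ta}. Averaging over
their unitary groups and taking a pointwise weak cluster point, we get a unital
positive map $Q_1\to(C\otimes A)'$. The $u_g$ normalize $(C\otimes A)'$, so
averaging with an invariant mean on $G$ gives a unital positive map
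$(C\otimes A)'\to\End_\cC(\cH)$.

Both maps commute with conjugation by the right action of $\Lambda$. Composing
them with the state in (b), we obtain a $\Lambda$-invariant state on $Q_1$. By
Lemma~\ref{T} there is a nonzero finite projection $r_1\in Q_1$ commuting with
$N$. Thus $r_1\cH$ is an $M$--$N$ bimodule of finite left dimension.

Choose $r$ as in Step 1 with $r_1r\neq0$. The polar decomposition of $r_1r$ shows
that a nonzero sub-bimodule of $r\cH$ embeds in $r_1\cH$. This sub-bimodule has
finite index, so $\cH$ contains an irreducible $M$--$N$ bimodule $K$ of finite
index.

\emph{Step 3: the action of $C$.} The group $F=\{g\in G:gK\cong K\}$ is finite.
Indeed, for $g\in F$ the bimodule $K\boxtimes\bar K\cong gK\boxtimes\bar K$
contains $gL^2M$. These are pairwise non-isomorphic, and $K\boxtimes\bar K$ has
finite index.

Let $z$ be the projection onto the sum of all the copies of $K$ in $\cH$. Then
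$z\cH\cong H_0\otimes K$ for a Hilbert space $H_0$, and $C$ acts on the first
factor. Let $R$ be the commutant of $C\otimes A$ and $N$ on $z\cH$. The
projections $u_gzu_g^*$, for $g\in G/F$, are mutually orthogonal, and $F$ acts on
$R$ by conjugation. If $x\in R$ is fixed by $F$, then $\sum_{g\in G/F}u_gxu_g^*$
is an endomorphism of $\cH$, so $x\in\mathbb{C}z$. It follows that
$\sum_{g\in F}u_gyu_g^*\geq z$ for every nonzero projection $y\in R$. Hence $R$
contains at most $|F|$ mutually orthogonal nonzero projections, and so it has a
minimal one. The range of a minimal projection has the form $H_\pi\otimes K$ with
$\pi\in\hat C$.

The translates $u_g(H_\pi\otimes K)\cong H_{g\pi}\otimes gK$ are irreducible
$(C\otimes A)$--$N$ bimodules. An element of $G$ that fixes both $\pi$ and the
class of $K$ lies in the finite group $F$, so it is trivial by
Definition~\ref{system}(iii). The translates are therefore pairwise
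non-isomorphic, hence orthogonal. They span $\cH$ by irreducibility, and this says
that $\cH\cong\Ind(\pi,K)$.
\end{proof}

From now until Theorem~\ref{main} we fix two Kazhdan systems,
$(G,C,\gamma,A,\alpha)$ and $(H,D,\eta,B,\beta)$. Their algebras are $\cC$ and
$\cD$, their canonical unitaries are $u_g$ and $v_h$, and their factors are $M$
and $N$. We assume that $\cC$ and $\cD$ are stably isomorphic.

Since both are unital, we can write $\cC=p\cL p$ and $\cD=p'\cL p'$ for full
projections $p,p'$ in a unital C*-algebra $\cL$. The functors $\cH\mapsto p\cH$
and $\cH\mapsto p'\cH$ are equivalences between the categories of
representations, and they commute with relative tensor products on the right. We
may thus regard bimodules over $\cC$ and over $\cD$ as bimodules over $\cL$, and
compare them. Each of $\cC$ and $\cD$ is a full corner of a matrix algebra over
the other. So, by Lemma~\ref{bal}, $\Ind(\pi,L^2M)$ is balanced over $\cD$ and
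$\Ind(\rho,L^2N)$ is balanced over $\cC$, for all $\pi\in\hat C$ and
$\rho\in\hat D$.

The group $G\times H$ acts on the isomorphism classes of $M$--$N$ equivalences:
$(g,h)K$ is $K$ with the actions
$x\cdot\xi\cdot y=\alpha_g^{-1}(x)\,\xi\,\beta_h^{-1}(y)$. Each of $G$ and $H$
acts freely. Let $\Sigma$ be the set of triples $(\pi,\rho,K)$, where
$\pi\in\hat C$, $\rho\in\hat D$ and $K$ is the class of an equivalence, such that
\begin{equation}\label{rel}
\Ind(\pi,K)\cong\Ind(\rho,L^2N).
\end{equation}
Tensoring with $\bar K$ shows that (\ref{rel}) is equivalent to
\begin{equation}\label{rel2}
\Ind(\pi,L^2M)\cong\Ind(\rho,\bar K).
\end{equation}
So the definition of $\Sigma$ is symmetric in the two systems.

\begin{lemma}\label{sigma}
The set $\Sigma$ is invariant under the action
$(\pi,\rho,K)\mapsto(g\pi,h\rho,(g,h)K)$ of $G\times H$. The triples in $\Sigma$
with a given $\rho$ form exactly one $G$-orbit, and those with a given $\pi$ form
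exactly one $H$-orbit.
\end{lemma}
\begin{proof}
Invariance under $G$ follows from (\ref{rules}) and (\ref{rel}). Invariance under
$H$ follows from (\ref{rules}) and (\ref{rel2}), since the conjugate of $(1,h)K$
is $h\bar K$.

Fix $\rho$. Applying Proposition~\ref{induced} to each system in turn, we find
$\pi\in\hat C$, $\rho'\in\hat D$ and bimodules $K$, $L$ of finite index with
$$\Ind(\rho,L^2N)\cong\Ind(\pi,K),\qquad \Ind(\pi,L^2M)\cong\Ind(\rho',L).$$
By (\ref{rules}), $\Ind(\rho,L^2N)\cong\Ind(\rho',L\boxtimes K)$. The left side is
irreducible, so $L\boxtimes K$ is irreducible. By (\ref{res}) it is then isomorphic
to some $hL^2N$. Hence it has index $1$, and so does $K$. Thus
$(\pi,\rho,K)\in\Sigma$. By Lemma~\ref{irr}, every other triple with the same
$\rho$ lies in its $G$-orbit. The last assertion follows by symmetry.
\end{proof}

For an $M$--$N$ equivalence $K$, put
$$U_K=\{\pi:(\pi,\rho,K)\in\Sigma\mbox{ for some }\rho\},\qquad
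V_K=\{\rho:(\pi,\rho,K)\in\Sigma\mbox{ for some }\pi\}.$$
So far we have matched only the points of the two spectra. The Kazhdan projections
will now match the algebras.

\begin{proposition}\label{corner}
The sets $U_K$ and $V_K$ are open, and the corresponding ideals $I_K\subseteq C$
and $J_K\subseteq D$ admit an imprimitivity bimodule $E$ with the following
property. Whenever $(g,h)K\cong K$, there is a linear bijection $\kappa$ of $E$
such that, for $c\in C$, $d\in D$ and $x,y\in E$,
$$\kappa(cxd)=\gamma_g(c)\kappa(x)\eta_h(d),\qquad
\langle\kappa(x),\kappa(y)\rangle_D=\eta_h(\langle x,y\rangle_D).$$
\end{proposition}
\begin{proof}
Let $P=\End_N(K\oplus L^2N)$, a finite factor, and let $e,f\in P$ be the
projections onto the two summands. Then $M=ePe$, $N=fPf$ and $K\cong eL^2(P)f$.
Consider the $\cL$--$P$ bimodules
$$\cH_\pi=\Ind(\pi,eL^2P),\qquad\cH'_\rho=\Ind(\rho,fL^2P).$$
Multiplication by $f$ on the right is an equivalence from $P$-modules to
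$N$-modules, and it takes these bimodules to the two sides of (\ref{rel}). So they
are irreducible, and $\cH_\pi\cong\cH'_\rho$ if and only if
$(\pi,\rho,K)\in\Sigma$.

Let $\cR$ be the C*-algebra generated by $\cL$ and the right multiplications
$R_x$, $x\in P$, on the direct sum of all the $\cH_\pi$ and all the $\cH'_\rho$.
Let $\Gamma$ be a group with property (T) that generates $A$. The map
$s\mapsto sR_{s^*}$ is a homomorphism from $\Gamma$ to the unitary group of the
corner of $\cR$ with unit $pR_e$. Let $q\in\cR$ be the image of the Kazhdan
projection. Its range consists of the vectors $\xi=p\xi e$ with $a\xi=\xi a$ for
all $a\in A$. In particular $q$ commutes with $C$. Define $q'\in\cR$ in the same
way from $B$, $p'$ and $f$.

We compute $q$ on each summand. An $M$--$M$ equivalence has a nonzero central
vector only if it is isomorphic to $L^2M$, and the central vectors of $L^2M$ are
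the multiples of $\hat1$. Since $p\cH_\pi e=\Ind(\pi,L^2M)$, equation (\ref{res})
gives
\begin{equation}\label{range}
q\cH_\pi=\delta_1\otimes H_\pi\otimes\hat e .
\end{equation}
Given $\rho$, choose $(\pi',\rho,K')\in\Sigma$. Then
$p\cH'_\rho e\cong\Ind(\pi',K'\boxtimes\bar K)$. This has a nonzero central vector
exactly when $gK'\cong K$ for some $g\in G$. By Lemma~\ref{sigma} and symmetry we
conclude that
\begin{equation}\label{support}
q\cH'_\rho\neq0\iff\rho\in V_K,\qquad q'\cH_\pi\neq0\iff\pi\in U_K .
\end{equation}
In particular, every summand on which $q$ is nonzero is isomorphic to some
$\cH_\pi$.

Let $\tau_P$ be the trace of $P$, and let $c\in C$, $a\in A$, $x\in P$. By
(\ref{range}),
$$q\,(c\otimes a)u_gR_x\,q=
\begin{cases}\dfrac{\tau_P(ax)}{\tau_P(e)}\;cq& \mbox{if } g=1,\\[2mm]
0&\mbox{if } g\neq1\end{cases}$$
on each $\cH_\pi$, and therefore in $\cR$. Since $q\leq p$, it follows that
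$q\cR q=Cq$. The homomorphism $c\mapsto cq$ is injective, because on $q\cH_\pi$ it
is $\pi$. We have thus identified $C$ with $q\cR q$, and in the same way $D$ with
$q'\cR q'$.

Put $E=q\cR q'$. It is an imprimitivity bimodule between the ideals
$I_K=\overline{\mathrm{span}}\,EE^*$ of $C$ and
$J_K=\overline{\mathrm{span}}\,E^*E$ of $D$. As $\cR$ acts irreducibly on
$\cH_\pi$ and $q\cH_\pi\neq0$, we have $\pi(I_K)\neq0$ if and only if
$q'\cH_\pi\neq0$. By (\ref{support}), $U_K$ is the spectrum of $I_K$. Likewise
$V_K$ is the spectrum of $J_K$. In particular both sets are open.

Finally, suppose that $(g,h)K\cong K$. Then there is a unitary $w$ on $K$ with
$w(x\xi y)=\alpha_g(x)w(\xi)\beta_h(y)$. Conjugation by $w\oplus\beta_h$ is an
automorphism $\lambda$ of $P$ that restricts to $\alpha_g$ on $M$ and to $\beta_h$
on $N$. Composing the right action with $\lambda$ turns $\cH_\pi$ into a copy of
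$\cH_{g^{-1}\pi}$, and $\cH'_\rho$ into a copy of $\cH'_{h^{-1}\rho}$. So there is
an automorphism $\tilde\lambda$ of $\cR$ that fixes $\cL$ pointwise and sends
$R_x$ to $R_{\lambda(x)}$.

We have $u_g\tilde\lambda(sR_{s^*})u_g^*=\alpha_g(s)R_{\alpha_g(s)^*}$ for
$s\in\Gamma$. Since $\alpha_g(\Gamma)$ also generates $A$, it follows that
$u_g\tilde\lambda(q)u_g^*=q$. Similarly $v_h\tilde\lambda(q')v_h^*=q'$. Hence
$$\kappa(x)=u_g\tilde\lambda(x)v_h^*$$
maps $E$ onto itself. The two required identities follow from the covariance
relations for $u_g$ and $v_h$.
\end{proof}

\begin{theorem}\label{main}
Let $(G,C,\gamma,A,\alpha)$ and $(H,D,\eta,B,\beta)$ be Kazhdan systems with
factors $M$ and $N$. Assume that $0$ and $1$ are the only invariant central
projections of $C$ and of $D$, and that $(C\otimes A)\rtimes G$ is stably
isomorphic to $(D\otimes B)\rtimes H$. Then there are central projections $z\in C$
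and $z'\in D$, with stabilizers $G_0$ and $H_0$, and an isomorphism
$\varphi:G_0\to H_0$, such that the following hold.
\begin{itemize}
\item[(i)] The subgroups $G_0$ and $H_0$ have finite index, and
$$\sum_{g\in G/G_0}\gamma_g(z)=1,\qquad\sum_{h\in H/H_0}\eta_h(z')=1 .$$
\item[(ii)] There is an isomorphism $\psi:zC\otimes\K\to z'D\otimes\K$ such that,
for each $g\in G_0$, the automorphisms $\psi(\gamma_g\otimes\id)\psi^{-1}$ and
$\eta_{\varphi(g)}\otimes\id$ differ by an inner automorphism.
\item[(iii)] There is an $M$--$N$ equivalence $K$ with $(g,\varphi(g))K\cong K$
for each $g\in G_0$.
\end{itemize}
\end{theorem}
\begin{proof}
By Lemma~\ref{sigma}, the sets $U_K$ cover $\hat C$ and $U_{(g,h)K}=gU_K$. The
same lemma shows that if $U_K$ meets $U_{K'}$, then $K'\cong(1,h)K$ for some $h$,
and so $U_K=U_{K'}$. These sets are open by Proposition~\ref{corner}, and $\hat C$
is compact. So the distinct nonempty sets $U_K$ form a finite partition of $\hat C$
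into open sets, which is permuted by $G$. The corresponding ideals are direct
summands of $C$. Since $C$ has no nontrivial invariant central projection, $G$
permutes them transitively. The same holds for the sets $V_K$ and the group $H$.

Fix $K$ with $U_K\neq\emptyset$, and write $I_K=zC$ and $J_K=z'D$. Then (i) holds.
An element $g$ stabilizes $U_K$ if and only if $(g,h)K\cong K$ for some $h\in H$,
and similarly for $V_K$. Thus the stabilizer of $K$ in $G\times H$ projects onto
$G_0$ and onto $H_0$. It meets $G\times\{1\}$ and $\{1\}\times H$ trivially, so it
is the graph of an isomorphism $\varphi$. This gives (iii).

An imprimitivity bimodule between separable stable C*-algebras is given by an
isomorphism of the algebras, which is unique up to an inner automorphism
\cite[Section 3]{BGR}. Let $\psi$ be an isomorphism that gives $E\otimes\K$, with
$E$ as in Proposition~\ref{corner}. The map $\kappa$ shows that
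$(\eta_{\varphi(g)}\otimes\id)^{-1}\psi(\gamma_g\otimes\id)$ gives the same
bimodule. This proves (ii).
\end{proof}

The subgroups cannot be avoided, because (i) implies that
$(C\otimes A)\rtimes G$ is a matrix algebra over $(zC\otimes A)\rtimes G_0$.

\begin{corollary}\label{spaces}
In Theorem~\ref{main}, suppose that $C=C(X)$ and $D=C(Y)$, and that no clopen
subset of $X$ or $Y$, other than the empty set and the whole space, has a finite
orbit. Then there are an isomorphism $\varphi:G\to H$ and a homeomorphism
$\chi:X\to Y$ with $\chi(gx)=\varphi(g)\chi(x)$.
\end{corollary}
\begin{proof}
Here $z=1$ and $z'=1$. Let $\chi$ be the map induced by $\psi$ on primitive ideal
spaces, on which inner automorphisms act trivially.
\end{proof}

\begin{corollary}\label{cancel}
Let $A$ and $B$ be Kazhdan algebras, and let $C$ and $D$ satisfy
Definition~\ref{system}(ii). If $C\otimes A$ is stably isomorphic to $D\otimes B$,
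then $C$ is stably isomorphic to $D$.
\end{corollary}
\begin{proof}
Take both groups to be trivial. By Lemma~\ref{sigma}, the sets $U_K$ for distinct
classes $K$ are disjoint, and so are the sets $V_K$. Hence $C=\bigoplus_KI_K$ and
$D=\bigoplus_KJ_K$, with finitely many nonzero terms. Each $I_K$ is stably
isomorphic to $J_K$, by Proposition~\ref{corner} and \cite{BGR}.
\end{proof}

We turn to Solel's algebras. Let $\{n_k\}$ be an increasing sequence with $n_1=1$
and $n_k|n_{k+1}$. Write $\delta(n_k)$ for its supernatural number and
$(\Omega,\sigma_0)$ for its odometer. By \cite[Theorem 3.4]{So}, for automorphisms
$\gamma$ of $C$ and $\alpha$ of $A$ we have
\begin{equation}\label{solel}
\cB_{\gamma\otimes\alpha}(\{n_k\})\cong
\big((C(\Omega)\otimes C)\otimes A\big)\rtimes\Z ,
\end{equation}
where $\Z$ acts by the product of $\sigma_0$, $\gamma$ and $\alpha$.

\begin{corollary}\label{bd}
Let $\alpha$ and $\beta$ generate strongly outer actions of $\Z$ on Kazhdan
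algebras. Let $\gamma$ and $\eta$ be automorphisms of algebras $C$ and $D$ that
satisfy Definition~\ref{system}(ii) and have no nontrivial central projections.
Suppose that $\cB_{\gamma\otimes\alpha}(\{n_k\})$ and
$\cB_{\eta\otimes\beta}(\{m_k\})$ are stably isomorphic. Then $C$ and $D$ are
stably isomorphic, and $\delta(n_k)/n=\delta(m_k)/m$ for some finite divisors $n$
of $\delta(n_k)$ and $m$ of $\delta(m_k)$.
\end{corollary}
\begin{proof}
The space $\hat C$ is connected, so the connected components of the spectrum of
$C(\Omega)\otimes C$ are the sets $\{\omega\}\times\hat C$. The central
projections therefore come from clopen subsets of $\Omega$. The same holds for $D$
and the second odometer $\Omega'$, so Theorem~\ref{main} applies to (\ref{solel}).

We get clopen sets $\Omega_0$ and $\Omega'_0$ whose translates, $n$ and $m$ in
number, partition the two odometers, and an isomorphism
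$$\psi:C(\Omega_0)\otimes C\otimes\K\to C(\Omega'_0)\otimes D\otimes\K .$$
It carries components of the spectrum to components. Passing to the corresponding
quotients gives $C\otimes\K\cong D\otimes\K$. The induced homeomorphism
$\Omega_0\to\Omega'_0$ is a flip conjugacy between the first return maps. These are
the odometers of $\delta(n_k)/n$ and $\delta(m_k)/m$, so the two numbers agree.
\end{proof}

\section{Example: $EL_3(\Z[t])$ and the irrational rotation}\label{example}

Let $R=\Z[t_1,\ldots,t_d]$, and let $\Gamma=EL_3(R)$ be the group generated by the
elementary matrices $e_{ij}(r)$, $r\in R$. Automorphisms of the ring $R$ act on
$\Gamma$ entrywise.

\begin{lemma}\label{el}
$C^*_r(\Gamma)$ is a simple exact Kazhdan algebra. Every group of automorphisms of
$R$ acts on it strongly outerly.
\end{lemma}
\begin{proof}
The group $\Gamma$ has property (T) by \cite{EJ}. Embed $R$ in $\mathbb{C}$. Then
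$\Gamma$ is Zariski dense in $SL_3(\mathbb{C})$, since it contains $SL_3(\Z)$. An
amenable normal subgroup of $\Gamma$ is virtually solvable by the Tits
alternative. Its Zariski closure is then a virtually solvable normal subgroup of
$SL_3(\mathbb{C})$, and so is central. The only cube root of unity in $R$ is $1$,
so the subgroup is trivial. For a linear group with no nontrivial amenable normal
subgroup, the reduced C*-algebra is simple and has a unique tracial state
\cite{BKKO}. It is exact by \cite{GHW}.

Suppose that an automorphism $\phi$ of $R$ is implemented by a unitary $w$ in the
group von Neumann algebra. The Fourier coefficients of $w$ are constant on each
set $\{\phi(s)gs^{-1}:s\in\Gamma\}$, so one of these sets is finite. Hence
$\phi(s)=gsg^{-1}$ for some $g$ and all $s$ in a subgroup of finite index. For each
$i$ this subgroup contains $e_{12}(kt_i)e_{21}(k)$ for some $k\geq1$. The trace
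$3+k^2t_i$ of this matrix must then be fixed by $\phi$. So $\phi(t_i)=t_i$ for all
$i$, and $\phi=\id$.
\end{proof}

Thus every countable amenable group of automorphisms of $R$, for instance $\Z^d$
or a solvable subgroup of $GL_d(\Z)$, has a strongly outer action on a Kazhdan
algebra. From now on we take $d=1$ and write
$$A_0=C^*_r(EL_3(\Z[t])).$$
Let $\alpha_0$ be the automorphism induced by $t\mapsto t+1$. The substitution
$t\mapsto-t$ conjugates $\alpha_0$ to its inverse.

Two homeomorphisms are \emph{flip conjugate} if one is conjugate to the other or
to its inverse. Two automorphisms are \emph{outer conjugate} if one is conjugate to
an inner perturbation of the other.

\begin{theorem}\label{complete}
Let $\gamma$ and $\eta$ be automorphisms of algebras $C$ and $D$ that satisfy
Definition~\ref{system}(ii), and assume that $0$ and $1$ are the only periodic
central projections of each. Then
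$$(C\otimes A_0)\rtimes_{\gamma\otimes\alpha_0}\Z\quad\mbox{and}\quad
(D\otimes A_0)\rtimes_{\eta\otimes\alpha_0}\Z$$
are stably isomorphic if and only if $\gamma\otimes\id_\K$ is outer conjugate to
$\eta\otimes\id_\K$ or to $\eta^{-1}\otimes\id_\K$. When $C$ and $D$ are
commutative, the two crossed products are isomorphic if and only if the underlying
homeomorphisms are flip conjugate.
\end{theorem}
\begin{proof}
The conditions are necessary by Lemma~\ref{el}, Theorem~\ref{main} and
Corollary~\ref{spaces}, since $z=1$, $z'=1$ and $\varphi=\pm\id$. For the converse,
recall that the crossed product by an automorphism is unchanged by conjugation,
inner perturbation and inversion, and that $\alpha_0^{-1}$ is conjugate to
$\alpha_0$.
\end{proof}

The theorem covers all automorphisms of simple separable unital nuclear algebras
with a trace. It also covers all homeomorphisms of connected compact metrizable
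spaces, and all totally minimal homeomorphisms (those whose nonzero powers are all
minimal) of compact metrizable spaces.

We now show that the information recovered in Theorem~\ref{main} is not contained
in K-theory and the tracial von Neumann algebra. Write $\T=\mathbb{R}/\Z$ and fix
an irrational $\theta$. Let $W$ be a contractible, locally connected, compact
metrizable space. By the Hahn-Mazurkiewicz theorem there is a continuous surjection
$c:[0,1]\to W$. The function
$$f(x)=c\big(\sin^2(1/\mathrm{dist}(x,0))\big),\qquad x\in\T\setminus\{0\},$$
is continuous and maps every punctured neighbourhood of $0$ onto $W$. Set
$$X_W=\big\{(x,(w_j)_{j\in\Z})\in\T\times W^\Z:\ w_j=f(x+j\theta)
\mbox{ whenever }x+j\theta\neq0\big\}$$
and $T(x,(w_j))=(x+\theta,(w_{j+1}))$. Then $X_W$ is compact, and $T$ is a
homeomorphism that extends the rotation. The fibre of $X_W\to\T$ over $x$ is a copy
of $W$ if $x\in\Z\theta$, and is a point otherwise. In particular $X_W$ is
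connected. If $W$ is a point, then $X_W=\T$.

\begin{lemma}\label{blowup}
Every nonzero power of $T$ is minimal and uniquely ergodic, and $X_W\to\T$ is an
isomorphism of measure spaces for the invariant measures. The inclusion
$C(\T)\subseteq C(X_W)$ induces an isomorphism on K-theory.
\end{lemma}
\begin{proof}
The one-point fibres are dense in $X_W$. Indeed, consider a point over $-j\theta$
whose $j$th coordinate is $w$. Choose $x_i\to-j\theta$ outside $\Z\theta$ with
$f(x_i+j\theta)\to w$. The other coordinates converge by continuity of $f$. A
nonempty closed set that is invariant under $T^n$, $n\neq0$, projects onto $\T$. So
it contains all the one-point fibres and equals $X_W$. A $T^n$-invariant
probability measure projects to Lebesgue measure, for which $\Z\theta$ is null.
This proves the first assertion.

Let $X^{(r)}$ be the image of $X_W$ when only $x$ and the $w_j$ with $|j|\leq r$ are
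kept, and let $S=\{j\theta:|j|\leq r\}$. The map $X^{(r)}\to\T$ is a homeomorphism
over $\T\setminus S$. Over $S$ it is the projection $S\times W\to S$, which is a
homotopy equivalence. By the five lemma it induces an isomorphism on K-theory. Now
use $X_W=\varprojlim X^{(r)}$ and the continuity of K-theory.
\end{proof}

Fix a sequence $\{n_k\}$ as in Section~\ref{structure}. Let $\gamma_W$ be the
automorphism of $C(X_W)\otimes\cZ$ induced by $T$ and the identity of $\cZ$, and put
$$\cE_W=\cB_{\gamma_W\otimes\alpha_0}(\{n_k\}).$$
We write $\cE$ for this algebra when $W$ is a point. By (\ref{solel}), the map
$X_W\to\T$ gives a unital inclusion $\cE\subseteq\cE_W$.

\begin{theorem}\label{family}
Let $W$ and $W'$ be contractible, locally connected, compact metrizable spaces.
\begin{itemize}
\item[(i)] $\cE_W$ is simple, separable, unital, exact and $\cZ$-stable, and it has
a unique tracial state $\tau$.
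\item[(ii)] The inclusion $\cE\subseteq\cE_W$ is a KK-equivalence, and
$\pi_\tau(\cE)''=\pi_\tau(\cE_W)''$.
\item[(iii)] If $\cE_W$ and $\cE_{W'}$ are stably isomorphic, then $W$ and $W'$ are
homeomorphic.
\end{itemize}
In particular, the algebras $\cE_W$ fall into continuum many stable isomorphism
classes.
\end{theorem}
\begin{proof}
(i) The algebra $\cZ\otimes A_0$ is simple and has a unique tracial state. So the
ideals of $C(X_W)\otimes\cZ\otimes A_0$ correspond to the open subsets of $X_W$,
and its tracial states correspond to the probability measures on $X_W$. By
Lemma~\ref{blowup}, each nonzero power of $\gamma_W\otimes\alpha_0$ has no
nontrivial invariant ideal and has exactly one invariant tracial state. Simplicity
and uniqueness of the trace now follow from \cite[Theorem 3.5 and Proposition
3.1]{So}. By (\ref{solel}), $\cE_W$ is a crossed product of a separable unital exact
algebra by $\Z$, and it has $\cZ$ as a tensor factor.

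(ii) Let $Z$ be the mapping cone of $C(\T)\subseteq C(X_W)$. It is separable and
commutative, and $K_*(Z)=0$ by Lemma~\ref{blowup}. By the universal coefficient
theorem it is KK-equivalent to $0$. The same then holds for
$Z_1=C(\Omega)\otimes Z\otimes\cZ\otimes A_0$ and, by the Pimsner-Voiculescu
sequence in KK-theory, for $Z_1\rtimes\Z$. This last algebra is the mapping cone of
$\cE\subseteq\cE_W$, so the inclusion is a KK-equivalence. (See \cite[Sections 19
and 23]{Bl} for these tools.) Also by Lemma~\ref{blowup}, $\pi_\tau(C(\T))$ is
weakly dense in $\pi_\tau(C(X_W))$. Since $\cE$ and $C(X_W)$ generate $\cE_W$, the
two von Neumann algebras coincide.

(iii) Apply Theorem~\ref{main} to (\ref{solel}), with
$C=C(\Omega\times X_W)\otimes\cZ$ and $D=C(\Omega\times X_{W'})\otimes\cZ$, and pass
to primitive ideal spaces. As $X_W$ and $X_{W'}$ are connected, we obtain nonempty
clopen sets $\Omega_0,\Omega'_0\subseteq\Omega$ and a homeomorphism
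$$\chi:\Omega_0\times X_W\to\Omega'_0\times X_{W'}$$
that conjugates a nonzero power $S$ of $\sigma_0\times T$ to a nonzero power of the
corresponding map for $W'$.

Call two points \emph{asymptotic} if the distance between their images under $S^j$
tends to $0$ as $|j|\to\infty$. Points in different fibres over $\Omega\times\T$ are
not asymptotic, because the rotation of $\Omega\times\T$ is an isometry. Points in
the same fibre differ in at most one coordinate $w_j$, so they are asymptotic. The
asymptotic classes are therefore the fibres, which are points and copies of $W$, and
copies of $W$ do occur. The same holds for $W'$. Since $\chi$ preserves asymptotic
classes, $W$ and $W'$ are homeomorphic.

For the last statement, given $J\subseteq\{3,4,\ldots\}$, let $W$ be a dendrite
whose branch points have exactly the orders in $J$. Different sets $J$ give
non-homeomorphic spaces.
\end{proof}

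For simple exact $\cZ$-stable unital algebras with a trace, the order on $K_0$ and
the Cuntz semigroup are determined by K-theory, traces and their pairing
\cite{Ro,BPT}. So all the algebras $\cE_W$ also have the same Elliott invariant and
the same Cuntz semigroup.

It is instructive to remove the factors $\cZ$ and $A_0$. The proof of (i) and (ii)
then shows that the generalized Bunce-Deddens algebra of $(X_W,T)$ is simple and has
the same K-theory and trace as Solel's algebra $\cB_\theta(\{n_k\})$. Both algebras
are nuclear and satisfy the universal coefficient theorem, and both are
$\cZ$-stable by \cite{EN}, since the systems are uniquely ergodic. By \cite{CGSTW}
they are isomorphic. Thus the space $W$, which $\cE_W$ remembers, is lost entirely
without the Kazhdan factor.

\begin{thebibliography}{99}

\bibitem{AW} C. A. Akemann and M. E. Walter, Unbounded negative definite
functions, Canad. J. Math. 33 (1981), 862--871.

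\bibitem{Bi} D. Bisch, Bimodules, higher relative commutants and the fusion algebra
associated to a subfactor, Fields Inst. Commun. 13 (1997), 13--63.

\bibitem{Bl} B. Blackadar, \emph{K-theory for operator algebras}, 2nd ed.,
Cambridge University Press, 1998.

\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, C*-simplicity
and the unique trace property for discrete groups, Publ. Math. IH\'ES 126 (2017),
35--71.

\bibitem{BGR} L. G. Brown, P. Green and M. A. Rieffel, Stable isomorphism and
strong Morita equivalence of C*-algebras, Pacific J. Math. 71 (1977), 349--363.

\bibitem{Br} N. P. Brown, Kazhdan's property T and C*-algebras, J. Funct. Anal. 240
(2006), 290--296.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{C*-algebras and finite-dimensional
approximations}, Amer. Math. Soc., 2008.

\bibitem{BPT} N. P. Brown, F. Perera and A. S. Toms, The Cuntz semigroup, the
Elliott conjecture, and dimension functions on C*-algebras, J. Reine Angew. Math.
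621 (2008), 191--211.

\bibitem{BD} J. W. Bunce and J. A. Deddens, A family of simple C*-algebras related
to weighted shift operators, J. Funct. Anal. 19 (1975), 13--24.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White,
Classifying *-homomorphisms I: unital simple nuclear C*-algebras, arXiv:2307.06480.

\bibitem{CI} I. Chifan and A. Ioana, Amalgamated free product rigidity for group
von Neumann algebras, Adv. Math. 329 (2018), 819--850.

\bibitem{CJ} A. Connes and V. F. R. Jones, Property T for von Neumann algebras,
Bull. London Math. Soc. 17 (1985), 57--62.

\bibitem{DK} K. R. Davidson and E. G. Katsoulis, Isomorphisms between topological
conjugacy algebras, J. Reine Angew. Math. 621 (2008), 29--51.

\bibitem{EN} G. A. Elliott and Z. Niu, The C*-algebra of a minimal homeomorphism of
zero mean dimension, Duke Math. J. 166 (2017), 3569--3594.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative
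universal lattices, Invent. Math. 179 (2010), 303--347.

\bibitem{GPS} T. Giordano, I. F. Putnam and C. F. Skau, Topological orbit
equivalence and C*-crossed products, J. Reine Angew. Math. 469 (1995), 51--111.

\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, The Novikov conjecture for
linear groups, Publ. Math. IH\'ES 101 (2005), 243--268.

\bibitem{Ki} E. Kirchberg, Discrete groups with Kazhdan's property T and
factorization property are residually finite, Math. Ann. 299 (1994), 551--563.

\bibitem{OA} OpenAI, Radius of comparison equals half the mean dimension, preprint,
2026, github.com/openai/math.

\bibitem{Ph} N. C. Phillips, A simple separable C*-algebra not isomorphic to its
opposite algebra, Proc. Amer. Math. Soc. 132 (2004), 2997--3005.

\bibitem{Po} S. Popa, On a class of type II$_1$ factors with Betti numbers
invariants, Ann. of Math. 163 (2006), 809--899.

\bibitem{Ro} M. R{\o}rdam, The stable and the real rank of $\cZ$-absorbing
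C*-algebras, Internat. J. Math. 15 (2004), 1065--1084.

\bibitem{Sc} C. Schafhauser, KK-rigidity of simple nuclear C*-algebras,
arXiv:2408.02745.

\bibitem{So} B. Solel, Limit C*-algebras associated with an automorphism, arXiv
preprint, December 2003.

\bibitem{Ta} M. Takesaki, \emph{Theory of operator algebras III}, Springer, 2003.

\end{thebibliography}

\end{document}
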